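\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[shortlabels]{enumitem}
\def\reals{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\SS{\mathcal{S}}
\def\XX{\mathcal{X}}
\let\eps\varepsilon
\DeclareMathOperator{\polylog}{polylog}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{\Large Eliminating Depth Cycles for All Viewpoints:\\
Binary Space Partitions of Size $n^{o(d)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any $n$ pairwise openly disjoint simplices of dimension at most
$d-1$ in $\reals^d$ have a binary space partition of size
$n^{O(d^{5/6}\log d)}$. Consequently, $n$ such $(d-1)$-simplices can be cut by
hyperplanes into that many simplices so that no depth cycle is seen from any
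viewpoint. The best previous bound was the $O(n^{d-1})$ of Paterson and Yao
(1990), and ours appears to be the first with an exponent sublinear in $d$.
Nothing is assumed about the shapes of the simplices, the distances between
them, or the precision of their coordinates.

In three dimensions no such improvement is possible. Eliminating the cycles
among $n$ triangles for all viewing directions can require $\Omega(n^2)$
pieces, even with curved cuts. This answers a question of Aronov, Miller and
Sharir.
\end{abstract}

\section{Introduction}

\paragraph*{The problem.}
Let $\T$ be a set of $n$ pairwise disjoint, relatively open $(d-1)$-simplices
in $\reals^d$. A \emph{viewpoint} is a point, possibly at infinity, that lies
on none of their supporting hyperplanes. For a given viewpoint, write
$o\prec o'$ if some line of sight meets $o'$ before it meets $o$. This relation
may have cycles. We want to cut the simplices, once, into few pieces among which
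the relation is acyclic for \emph{every} viewpoint.

The classical way to do this is a \emph{binary space partition} (BSP)
\cite{FKN}. One splits space by a hyperplane, and then splits each side
recursively, until no open cell meets an object. The size of the BSP is the
number of final cells.

\paragraph*{Background.}
For one fixed viewpoint in $\reals^3$, the worst case is about $n^{3/2}$
pieces. The lower bound is due to Chazelle et al.\ \cite{CEG}. Nearly matching
upper bounds were proved by Aronov and Sharir \cite{AS} for lines and by
Aronov, Miller and Sharir \cite{AMS} for triangles. They use Guth's polynomial
partitioning \cite{Guth}, and the pieces in \cite{AMS} are curved. De Berg
\cite{dB} obtained $O(n^{7/4}\polylog n)$ triangular pieces. The paper
\cite{AMS} closes by asking whether a subquadratic number of pieces can serve
all viewpoints at once.

Paterson and Yao \cite{PY} constructed BSPs of size $O(n^{d-1})$ for every
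$d\ge3$. For $d=3$ this is optimal among BSPs, by Chazelle's construction
\cite{Ch}. Better bounds are known for special inputs, such as axis-parallel
rectangles \cite{DMS} and axis-parallel subdivisions, for which the exponent is
$(d+1)/3$ \cite{HST}; see the survey \cite{Toth}. For general simplices we know
of no published improvement on the exponent $d-1$ in any dimension. Even the
recurrence of \cite{AMS}, applied to the $(d-2)$-faces, only points to the
exponent $d/2$, with curved cuts and for a single viewpoint.

\paragraph*{Our contribution.}
We prove that the exponent is sublinear in the dimension: there is always a BSP
of size $O_d(n^{cd^{5/6}\log d})$, where $c$ is an absolute constant
(Theorem~\ref{thm:main}). We also answer the question of \cite{AMS} in the
negative (Theorem~\ref{thm:lower}).

The construction removes the faces of the simplices from the cells, and there
are two obstacles.
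\begin{enumerate}[(i),wide,labelindent=0pt]
\item \emph{Faces of large codimension.} A polynomial partition removes flats
of codimension $k$ with exponent about $d/k$, but its cells are not convex. The
usual convex substitute, projection to $\reals^{d-k+1}$, has exponent $d-k+1$.
We obtain the exponent $O(d^{3/2}\log d/k)$ with hyperplane cuts, by repeatedly
moving the flats to a balanced position. This part does not use disjointness.

\item \emph{Faces of small codimension.} Here disjointness is essential. Two
disjoint flats have a linear certificate of disjointness, and every point
visibly misses at least one of the two. The certificate involves all $d+1$
barycentric coordinates of the current cell, whose magnitudes may be
arbitrarily far apart. We show that $O(d^{5/6})$ well-chosen affine functions
suffice to separate a point from a constant fraction of the flats.
\end{enumerate}

\paragraph*{Related ideas.}
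The distinction in \cite{AMS} between triangles that pierce a cell and those
that slice it becomes our notion of a minimal face. Lemma~\ref{lem:states} is
in the spirit of their observation that only $O(\log n)$ surfaces accumulate
along one path of the recursion. The balanced position is a version of
Forster's transform \cite{Fo} and of the geometric position of a Brascamp--Lieb
datum \cite{BCCT}. Hopkins et al.\ \cite{HKLM} used Forster's transform for
point location among hyperplanes. The products of projections in
Section~\ref{sec:high} are those of Kaczmarz's method. The pairwise argument in
Section~\ref{sec:low} is inspired by Yannakakis's protocol for the clique
versus independent set problem \cite{Ya}.

\section{Eliminating cycles in a set of simplices}

\paragraph*{The setup and some notation.}
Constants in $O(\cdot)$ are absolute. Constants in $O_d(\cdot)$, and the
constant and exponent in $\polylog n$, may depend on $d$. We assume in this
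section that $d$ exceeds a sufficiently large absolute constant. For smaller
$d$, Theorem~\ref{thm:main} follows by cutting along $n$ hyperplanes that
contain the simplices and enlarging the constant $c$.

A \emph{partition tree} is a binary tree whose nodes carry open convex
\emph{cells}. The cell of an inner node is split by a hyperplane into the cells
of its two children. The root cell is $\reals^d$ unless stated otherwise. The
tree \emph{clears} a set if no leaf cell meets that set, so a BSP is a tree
that clears all the objects. To \emph{cut} a cell by a set of hyperplanes is to
split it by them one after another. Recall that $h$ hyperplanes determine at
most $(h+1)^d$ open cells. For a flat $F$, let $N_F$ be the space of affine
functions that vanish on $F$. Its dimension is the codimension of $F$.

\paragraph*{Counting states.}
Our trees are grown in steps, and each current cell carries a \emph{state}. If
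the state $s$ is not terminal, the cell is cut by a set $H_s$ of hyperplanes,
and each resulting cell receives a state from a list of \emph{successors} of
$s$. Both $H_s$ and the list depend only on $s$. The next lemma shows that the
number of successors matters much more than the number of hyperplanes.

\begin{lemma}\label{lem:states}
Suppose that $|H_s|\le h$, that each state has at most $B$ successors, and that
a terminal state is always reached within $T$ steps. Then the tree has depth at
most $Th$ and at most $B^T(Th+1)^d$ leaves.
\end{lemma}
\begin{proof}
There are at most $B^T$ complete sequences of states. All leaves with the same
sequence were cut by the same set of at most $Th$ hyperplanes. They are the
intersections of the root cell with distinct cells of the arrangement of that
set.
\end{proof}

\paragraph*{Three tools.}
The first is the $\eps$-net theorem \cite{HW}. In a finite probability space
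with a family of ranges of VC-dimension $v\ge1$, some set of
$O((v/\eps)\log(2/\eps))$ elements meets every range of measure at least
$\eps$. The other two are variants of known results, and we prove them in the
Appendix.

\begin{lemma}[Balanced position]\label{lem:balance}
Let $\G$ be a nonempty finite set of flats of codimension at least $k\ge1$ in
$\reals^d$, and put $\gamma=k/(d+1)$. There are linearly independent affine
functions $y=(y_1,\dots,y_u)$, with $1\le u\le d+1$, and orthogonal projections
$P_F$ of $\reals^u$, for $F\in\G$, such that $P_F\,y(x)=0$ for all $x\in F$,
and
\[
 \frac1{|\G|}\sum_{F\in\G}|P_Fv|^2\ge\frac\gamma2|v|^2
 \qquad\text{for all }v\in\reals^u .
\]
\end{lemma}

\begin{lemma}[Cuttings]\label{lem:cutting}
Consider a finitely supported probability distribution on the affine functions
on $\reals^D$, where $D\ge1$, and let $0<\delta<1$. Any bounded set can be
covered, except for points on finitely many hyperplanes, by
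$(2D/\delta)^{O(D)}$ open simplices, such that on each simplex the functions
that take both signs have probability at most $\delta$.
\end{lemma}

\subsection{Flats of large codimension}\label{sec:high}

\begin{prop}\label{prop:high}
Let $3\sqrt d\,\ln d\le k\le d$. Any $n\ge2$ flats of codimension at least $k$
in $\reals^d$, disjoint or not, are cleared by a partition tree of depth
$O_d(\log n)$ with $O_d(n^{\alpha})$ leaves, where
$\alpha=O(d^{3/2}\log d/k)$.
\end{prop}

Put
\[
 \gamma=\frac k{d+1},\qquad t=\gamma\sqrt d,\qquad
 m=\Big\lceil\frac4\gamma\ln(4d+4)\Big\rceil .
\]
The assumption on $k$ gives $t\ge2\ln(5d+5)$. The following lemma describes one
step. It discards a small fraction of the flats, almost all of which miss the
cell, and it leaves few possibilities for the set that is kept.

\begin{lemma}\label{lem:highstep}
For every nonempty finite set $\G$ of flats of codimension at least $k$, there
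are a set $H$ of $d^{O(1)}$ hyperplanes and a list of $e^{O(mt)}$ subsets of
$\G$, each of size at most $(1-\gamma/4)|\G|$, with the following property. For
every open cell $\sigma$ of the arrangement of $H$, some set in the list
contains all but at most $e^{-t}|\G|$ of the flats of $\G$ that meet $\sigma$.
\end{lemma}
\begin{proof}
Take $y$ and $P_F$ from Lemma~\ref{lem:balance}, and put $M=2m(d+1)$. Let $H$
consist of the zero sets of the functions $y_a$ and $My_a-jy_b$, for $a\ne b$
and integers $|j|\le M$. These functions are nonzero, and we omit any that are
constant. Throughout a cell $\sigma$, a single coordinate $y_b$ has the largest
absolute value, and every ratio $y_a/y_b$ stays in an interval of length $1/M$.

Fix $x\in\sigma$ and put $\xi=y(x)/|y(x)|$. Suppose that $F$ meets $\sigma$ at
a point $z$. Then $P_F$ annihilates $y(z)/y_b(z)$. This vector is within
distance $\sqrt u/M$ of $y(x)/y_b(x)$, whose norm is at least $1$. Hence
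\begin{equation}\label{eq:near}
 |P_F\xi|\le \frac1{2m}\qquad\text{for every $F\in\G$ that meets }\sigma .
\end{equation}

Let $\|\cdot\|$ be the Frobenius norm. For a nonzero $u\times u$ matrix $W$,
define
\[
 \G_W=\{F\in\G:\ \|P_FW\|^2>(\gamma/4)\|W\|^2\}.
\]
The ratio $\|P_FW\|^2/\|W\|^2$ is at most $1$, and its average is at least
$\gamma/2$, by Lemma~\ref{lem:balance} applied to the columns of $W$. Thus
$|\G_W|\ge(\gamma/4)|\G|$.

Call a cell $\sigma$ \emph{heavy} for $W$ if it meets more than $e^{-t}|\G|$
flats of $\G_W$. There are only $d^{O(d)}$ cells. Random sampling therefore
gives a set $\G^*_W\subseteq\G_W$, of size $e^td^{O(1)}$, that contains a flat
meeting $\sigma$ for every heavy cell $\sigma$. Fix one such set for each $W$.

Given $\sigma$, start with $W=I$. As long as $\sigma$ is heavy for $W$, choose
$F\in\G^*_W$ that meets $\sigma$, and replace $W$ by $(I-P_F)W$. This
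multiplies $\|W\|^2$ by less than $1-\gamma/4$. By \eqref{eq:near}, it
increases $|W\xi-\xi|$ by at most $1/(2m)$, because
\[
 (I-P_F)W\xi-\xi=(I-P_F)(W\xi-\xi)-P_F\xi .
\]
In particular $W$ stays nonzero during the first $m$ replacements. After $m$
replacements we would have
\[
 \tfrac14\le|W\xi|^2\le\|W\|^2<(d+1)(1-\gamma/4)^m\le\tfrac14 ,
\]
which is impossible. So the process stops earlier, at a matrix $W$ for which
$\sigma$ is not heavy, and the set $\G\setminus\G_W$ is suitable for $\sigma$.
Over all cells, the number of matrices that can be reached is at most
$(e^td^{O(1)})^m=e^{O(mt)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Let a state be a set $\G$ of flats together with a step counter, starting with
all $n$ flats. Apply Lemma~\ref{lem:highstep} for
$T=\lceil4t/\gamma\rceil=\lceil4\sqrt d\,\rceil$ steps, or until $\G$ is empty.
Since $mtT=O(d\log d)$, Lemma~\ref{lem:states} shows that the tree has
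$d^{O(d)}$ leaves.

A flat that meets a leaf either belongs to the last state or was one of the
exceptions in some step. The number of such flats is at most
\[
 (1-\gamma/4)^Tn+\sum_{i\ge0}e^{-t}(1-\gamma/4)^in
 \le(1+4/\gamma)e^{-t}n\le e^{-t/2}n .
\]
Now repeat the whole construction in each leaf, with the flats that meet that
leaf. After $\lfloor2\ln n/t\rfloor+1$ repetitions no flat remains. The
exponent is $O(d\log d/t)=O(d^{3/2}\log d/k)$.
\end{proof}

\subsection{Disjoint flats of small codimension}\label{sec:low}

From now on we fix
\[
 k=\lceil d^{2/3}\rceil,\qquad R=\lceil d^{1/6}\rceil,\qquad
 D=R(k+R^2)+\lceil100(d+1)/R\rceil=O(d^{5/6}).
\]

\begin{prop}\label{prop:low}
Let $K$ be an open $d$-simplex. Let $\F$ be a finite set of positively weighted
flats, of codimensions between $1$ and $k$, such that each of them meets $K$
and no two have a common point in $K$. For every $r\ge2$ there is a partition
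tree with root cell $K$, depth $O_d(\log r)$, and $O_d(r^\beta)$ leaves, where
$\beta=O(D\log d)$, in which the flats meeting any one leaf carry at most $1/r$
of the total weight.
\end{prop}

\paragraph*{Certificates of disjointness.}
Let $w_0,\dots,w_d$ be the barycentric coordinates of $K$. Stiemke's lemma says
that a linear subspace of $\reals^{d+1}$ either contains a strictly positive
vector or is orthogonal to a nonzero nonnegative vector. For distinct
$F,G\in\F$, apply it, in the coordinates $w_b$, to the annihilator of
$N_F+N_G$. This subspace has no strictly positive vector, since
$F\cap G\cap K=\emptyset$. We get $h_{FG}\in N_F$ and $h_{GF}\in N_G$ with
\begin{equation}\label{eq:gap}
 h_{FG}+h_{GF}=\sum_{b=0}^d g_bw_b,\qquad g_b\ge0,\quad\text{not all $g_b=0$.}
\end{equation}
Fix one such identity for each unordered pair. The numbers $g_b$, and the
quantities derived from them below, depend on the pair.

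\paragraph*{The states.}
Put $\eps=1/(4d+4)$. A state consists of a set $\G\subseteq\F$ and a partition
of $\{0,\dots,d\}$ into \emph{classes}. Each class $C$ has a representative,
whose coordinate we denote by $w_C$, and each index $b$ has a number
$\ell_b>0$. Let $K'$ be the set of points of $K$ at which
\begin{equation}\label{eq:pin}
 \ell_bw_C\le w_b\le(1+\eps)^{|C|-1}\ell_bw_C
 \qquad\text{for all classes $C$ and all }b\in C .
\end{equation}
We maintain two invariants: the current cell lies in $K'$, and every flat of
$\F$ that meets it belongs to $\G$. Initially $\G=\F$, all classes are
singletons, and $\ell_b=1$.

A \emph{merging region} is a set
$\{\theta w_C<w_{C'}<(1+\eps)\theta w_C\}$, where $C\ne C'$ are classes and
$\theta>0$. If the cell lies in such a region, we can merge the two classes,
keep the representative of $C$, and multiply $\ell_b$ by $\theta$ for
$b\in C'$. Then \eqref{eq:pin} still holds on the cell.

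Let $\mu$ be the probability distribution on $\G$ that is proportional to the
weights. A region is \emph{useful} if the flats of $\G$ that meet its
intersection with $K'$ have $\mu$-measure at most $0.98$.

\begin{lemma}\label{lem:lowstep}
Suppose that no flat has $\mu$-measure greater than $0.01$. Then $K'$ can be
covered, except for points on finitely many hyperplanes, by $e^{O(D\log d)}$
regions, each of which is merging or useful and is an intersection of at most
$D+1$ open halfspaces.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:low}, assuming the lemma]
A state is terminal if $\G$ has at most $1/r$ of the original weight.
Otherwise, if some flat has measure greater than $0.01$, we cut by a hyperplane
that contains it and remove it from $\G$. In the remaining case we cut by all
the hyperplanes that bound the regions of Lemma~\ref{lem:lowstep}. Each
resulting cell contains a point of some region, and so lies in that region. If
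the region is merging, we merge the two classes. If it is useful, we keep only
the flats that meet its intersection with $K'$.

The invariants are preserved. Along any path there are at most $d$ merges, and
every other step multiplies the weight of $\G$ by at most $0.99$. So there are
at most $d+1+100\ln r$ steps. Lemma~\ref{lem:states} now gives the depth bound
and $O_d(r^{O(D\log d)}\log^dr)$ leaves. The logarithmic factor is absorbed by
increasing the exponent by $1$.
\end{proof}

The rest of this subsection proves Lemma~\ref{lem:lowstep}.

\paragraph*{Refutations.}
For a pair $\{F,G\}$ and a class $C$, put
\[
 g^C=\sum_{b\in C}g_bw_b,\qquad \bar g_C=\sum_{b\in C}g_b\ell_b .
\]
Since $(1+\eps)^d<1.3$, on $K'$ we have
\begin{equation}\label{eq:approx}
 0\le\bar g_Cw_C\le g^C\le1.3\,\bar g_Cw_C .
\end{equation}
For sets of classes $\XX$ (used exactly) and $\SS$ (used approximately), define
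\[
 \varphi_{F,G}^{\XX,\SS}
 =h_{FG}-\sum_{C\in\XX}g^C-\sum_{C\in\SS\setminus\XX}\bar g_Cw_C ,
\]
and set $\varphi_{F,F}^{\XX,\SS}=0$. On $G$ we have $h_{FG}=\sum_Cg^C$, by
\eqref{eq:gap}. Therefore
\begin{equation}\label{eq:valid}
 \varphi_{F,G}^{\XX,\SS}\ge0\quad\text{on }G\cap K' .
\end{equation}
A negative value at $x\in K'$ thus proves that $x\notin G$. The point of the
definition is that, for fixed $F$, $\XX$ and $\SS$, these functions lie in a
space of small dimension that does not depend on $G$.

No function $h_{FG}-\sum_{C\in\XX}g^C$ is identically zero. Indeed, the sum
$\sum_{C\in\XX}g^C$ is either positive on $K$ or identically zero. In the first
case $h_{FG}$ would be positive on $K$, and in the second case $h_{GF}$ would
be. This is impossible, since $F$ and $G$ meet $K$. We consider only points
$x\in K'$ that are \emph{generic}: they avoid the zero sets of these functions,
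and the finitely many other hyperplanes that appear below.

\paragraph*{Ties.}
The \emph{mass} of a class $C$ at $x$, for a given pair, is $\bar g_Cw_C(x)$.
The pair is \emph{tied} at $x$ if two classes have positive masses whose ratio
lies in $[1/4,4]$. Call $x$ \emph{resonant} if two independent samples from
$\mu$ form a tied pair with probability at least $0.1$.

The generic resonant points are covered by $d^{O(1)}$ merging regions. To see
this, note that for a resonant point there are classes $C\ne C'$ such that
$\ln(w_{C'}(x)/w_C(x))$ is within $\ln4$ of the random variable
$\ln(\bar g_C/\bar g_{C'})$ with probability at least $0.1/(d+1)^2$. For fixed
$C,C'$, consider the real numbers with this property. At most $10(d+1)^2$ of
them can have pairwise distances greater than $2\ln4$. So they are covered by
$O(d^3)$ intervals of length $\ln(1+\eps)$, and each interval gives a merging
region.

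\paragraph*{Winners and losers.}
Fix a generic point $x$ that is not resonant. Let $F\ne G$ be a pair that is
not tied at $x$. List its classes of positive mass as $C_1,\dots,C_q$, with
masses $m_1>\dots>m_q$. Then $m_{i+1}<m_i/4$.

Give $F$ the function $h_{FG}$ and give $G$ the function $h_{GF}$. We process
the list in order. At step $i$, the flat whose current function is smaller at
$x$ is the \emph{winner}, and the other is the \emph{loser}; equality is
resolved by a fixed order of the flats. We then subtract $g^{C_i}$ from the
function of the loser.

Just before step $i$ the two functions add up to $\sum_{j\ge i}g^{C_j}$. By
\eqref{eq:approx}, the value of this sum at $x$ is less than
$1.3\cdot\frac43m_i<2m_i$. So the function of the winner is less than $m_i$ at
$x$. After step $q$ the two functions add up to zero, so one of them is
negative at the generic point $x$. Subtracting further terms only lowers a
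function, and we conclude the following.
\begin{enumerate}[(a)]
\item If $F$ wins step $i$, if $\XX$ contains the classes of all earlier steps
that $F$ lost, and if $C_i\in\SS$, then $\varphi_{F,G}^{\XX,\SS}(x)<0$.
\item If the function of $F$ is negative at $x$ after step $q$, and if $\XX$
contains the classes of all steps that $F$ lost, then
$\varphi_{F,G}^{\XX,\SS}(x)<0$ for every $\SS$.
\end{enumerate}

The \emph{head} of the pair is the longest initial part of its list whose
classes have total size less than $R$. Tied pairs and pairs with $F=G$ are
given an empty head. For each $G\in\G$, let $\XX(G)$ be the set of classes that
belong to the head of $\{F,G\}$ with probability at least $1/R$, for
$F\sim\mu$. The expected total size of the head is less than $R$, so
\begin{equation}\label{eq:own}
 \sum_{C\in\XX(G)}|C|\le R^2 .
\end{equation}
Given $\SS$, we say that $F$ \emph{refutes} $G$ if
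$\varphi_{F,G}^{\XX(F),\SS}(x)<0$.

\begin{lemma}\label{lem:refute}
Choose $F_1,\dots,F_R$ independently from $\mu$. With probability at least
$0.03$, there is a set $\SS$ of at most $100(d+1)/R$ classes for which the
flats refuted by at least one $F_i$ have measure at least $0.03$.
\end{lemma}
\begin{proof}
Select each of the $d+1$ indices independently with probability $1/R$, and let
$\SS$ consist of the classes that contain a selected index. Let $Z$ be the
measure of the set of flats refuted by some $F_i$. We claim that
$\EE Z\ge0.07$.

Call an untied pair $F\ne G$ \emph{clean} if each class in its head belongs to
the set $\XX(\cdot)$ of the loser of the corresponding step. Otherwise the pair
is \emph{stuck}, at the first step where this fails. A random pair is distinct
and untied with probability at least $0.89$. So it is clean with probability at
least $0.4$, or it is stuck with probability at least $0.4$.

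Suppose that the first alternative holds, and consider a clean pair. If its
head is the whole list, then one of the two flats refutes the other, by (b).
Otherwise the head and the next class together have size at least $R$. With
probability at least $1-1/e$ one of these classes is in $\SS$, and then the
winner of its step refutes the loser, by (a). By the symmetry between $F$ and
$G$, the flat $F_1$ alone gives
$\EE Z\ge\frac12\cdot0.4\,(1-1/e)>0.07$.

Suppose that the second alternative holds. For a fixed $G$, let $p_C$ be the
probability, over $F$, that $\{F,G\}$ is stuck at a step with class $C$ and
loser $G$. If $p_C>0$ then $C\notin\XX(G)$, so in all cases $p_C<1/R$. Put
$s_G=\sum_Cp_C$. By symmetry, $\EE_G\,s_G\ge0.2$.

If $C\in\SS$, then every $F$ counted in $p_C$ refutes $G$, by (a), because the
pair did not get stuck at an earlier step. Let $\chi_C$ indicate that the
representative of $C$ was selected. The probability that no $F_i$ refutes $G$
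is at most
\[
 \EE\exp\Big(-R\sum_Cp_C\chi_C\Big)
 =\prod_C\Big(1-\frac{1-e^{-Rp_C}}R\Big)
 \le e^{-(1-1/e)s_G}\le1-(1-1/e)^2s_G .
\]
Here we used twice that $1-e^{-z}\ge(1-1/e)z$ for $0\le z\le1$. Hence
$\EE Z\ge0.2\,(1-1/e)^2>0.07$, which proves the claim.

Since $0\le Z\le1$, we have $Z\ge0.03$ with probability at least $0.04$. By
Markov's inequality, $|\SS|>100(d+1)/R$ with probability at most $0.01$. The
lemma follows.
\end{proof}

\paragraph*{From refutations to regions.}
A \emph{scheme} for a tuple $(F_1,\dots,F_R)$ consists of sets of classes
$\XX_1,\dots,\XX_R$, each of total size at most $R^2$, and a set $\SS$ of at
most $100(d+1)/R$ classes. Schemes are defined without reference to $x$, and
each tuple has $e^{O(D\log d)}$ of them.

Fix a scheme. All the functions $\varphi_{F_i,G}^{\XX_i,\SS}$, for $i\le R$ and
$G\in\G$, lie in the span of the spaces $N_{F_i}$, the coordinates in the
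classes of the sets $\XX_i$, and the coordinates $w_C$ with $C\in\SS$. This
span has dimension at most $D$. So the functions factor through a surjective
affine map $\pi\colon\reals^d\to\reals^{D'}$, with $1\le D'\le D$.

Apply Lemma~\ref{lem:cutting} to the set $\pi(K)$ and to these functions, with
$i$ uniform, $G\sim\mu$, and $\delta=0.01/R$. Call the preimages of the
resulting simplices the \emph{regions of the tuple}. Over all its schemes, a
tuple has $e^{O(D\log d)}$ regions, bounded by at most $Q=e^{O(D\log d)}$
hyperplanes in total.

Let $x$ be generic and not resonant, and suppose that the tuple satisfies the
conclusion of Lemma~\ref{lem:refute} for $x$. By \eqref{eq:own}, the sets
$\XX(F_i)$ and $\SS$ form a scheme. Consider a region of this scheme that
contains $x$. The flats $G$ for which one of the $R$ functions takes both signs
in the region have measure at most $R\delta=0.01$. For every other refuted flat
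$G$, one of its functions is negative at $x$ and nonpositive on the open
region, and hence negative throughout the region. By \eqref{eq:valid}, $G$
misses the intersection of the region with $K'$. These flats have measure at
least $0.02$, so the region is useful.

It remains to choose a few tuples that serve all points. Give $\G^R$ the
product measure. To each generic nonresonant point $x$ associate the range of
all tuples that have a useful region containing $x$. We have just seen that
each range has measure at least $0.03$. On any $v$ tuples the ranges induce at
most $(vQ+1)^d$ subsets, since the subset depends only on the cell of $x$ in an
arrangement of at most $vQ$ hyperplanes. So the VC-dimension is
$O(d\log(dQ))=d^{O(1)}$, and some $d^{O(1)}$ tuples meet every range. Their
useful regions, together with the merging regions found above, form the
required cover. This completes the proof of Lemma~\ref{lem:lowstep}.

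\subsection{The procedure for clearing the simplices}\label{sec:together}

Let $\T$ be a set of $n$ simplices of dimension at most $d-1$, and assume first
that their closures are pairwise disjoint. By a \emph{face} we mean a
relatively open face of one of them, including the simplex itself. There are at
most $2^{d+1}n$ faces, and they are pairwise disjoint. We may assume that $n$
is large in terms of $d$.

\paragraph*{The first phase.}
Cut by the facet hyperplanes of a simplex that contains all of $\T$ in its
interior. The cells outside it are empty and become leaves. Inside, apply
Proposition~\ref{prop:high} to the affine hulls of the faces of codimension
greater than $k$. This gives $O_d(n^\alpha)$ cells, with
$\alpha=O(d^{5/6}\log d)$, that meet only faces of codimension at most $k$.

\paragraph*{The second phase.}
Put $r=n^{1/k}\ge4$ and $\rho=2^{d+1}r$. Give each face of codimension $j$ the
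weight $\rho^j$, and let $\Phi(\sigma)$ be the total weight of the faces that
meet a cell $\sigma$. After the first phase,
$\Phi(\sigma)\le2^{d+1}n\rho^k<n^3$. We perform $6k$ rounds, and keep the depth
of the tree at $\polylog n$.

In each round, a current cell $\sigma$ is a bounded polytope with $\polylog n$
facets. Triangulate it into $\polylog n$ simplices, and cut it by the facet
hyperplanes of all of them. This creates $\polylog n$ cells, each contained in
an open simplex $K\subseteq\sigma$.

Call a face $f$ \emph{minimal} for $K$ if it meets $K$ but its relative
boundary does not. Since $K\cap\operatorname{aff}f$ is connected, it then
equals $K\cap f$. So the affine hulls of the minimal faces satisfy the
hypotheses of Proposition~\ref{prop:low}. We apply that proposition and use its
tree to subdivide each of the cells that lie in $K$.

Let $\sigma'$ be one of the resulting cells. The minimal faces that meet it
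weigh at most $\Phi(\sigma)/r$. Every other face that meets $K$ has a minimal
face on its boundary, whose weight is at least $\rho$ times its own. A minimal
face lies on the boundary of fewer than $2^{d+1}$ faces. So the nonminimal
faces weigh at most $2^{d+1}\Phi(\sigma)/\rho=\Phi(\sigma)/r$, and
\[
 \Phi(\sigma')\le2\Phi(\sigma)/r\le\Phi(\sigma)/\sqrt r .
\]
After $6k$ rounds $\Phi<1$, which means that no leaf meets a face. Each round
multiplies the number of cells by $r^\beta\polylog n$, and the number of rounds
depends only on $d$. The final tree thus has depth $\polylog n$ and
\[
 n^{\alpha+6\beta}\polylog n=O_d\big(n^{O(d^{5/6}\log d)}\big)
\]
leaves.

\paragraph*{Simplices that touch.}
Now assume only that the relative interiors are disjoint. Shrink each simplex
towards its centroid by the factor $1-1/j$. The closures become disjoint, so we
obtain a tree for each $j\ge2$, with bounds on size and depth that do not
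depend on $j$.

Describe each splitting hyperplane by an affine function whose coefficient
vector has norm $1$. Along a subsequence, all the trees have the same shape and
all these functions converge. The limit functions are nonzero, and they define
a partition tree once the nodes with empty cells are removed. Suppose that a
leaf of this tree contained a point of an original simplex. The leaf is defined
by strict inequalities, so for large $j$ the corresponding leaf would contain
the corresponding point of the shrunken simplex. This is a contradiction, so
the limit tree clears $\T$.

\subsection{All cycles are eliminated}

The last step is the standard use of a BSP \cite{FKN,PY}. Suppose that the
simplices have dimension $d-1$, and pass each of them down the tree. A part
that lies in the hyperplane of a node is stored there, and any other part is
divided between the children. No part reaches a leaf. Each node stores at most
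$n$ parts, and each part is a convex polytope with $\polylog n$ facets. We
triangulate it into $\polylog n$ pieces.

Given a viewpoint, list the pieces recursively. At each node, list first the
subtree on the far side of the hyperplane, then the pieces stored at the node,
and then the subtree on the near side. If the viewpoint lies on the hyperplane,
the node stores no pieces and a line of sight enters at most one side, so
either order will do. Otherwise a line of sight meets the near side, the
hyperplane, and the far side in this order, and it meets at most one piece
stored at the node. So $o\prec o'$ implies that $o$ is listed before $o'$. We
have proved our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for all
$d\ge2$. Any $n$ simplices of dimension at most $d-1$ in $\reals^d$, with
pairwise disjoint relative interiors, have a binary space partition of size
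$O_d(n^{cd^{5/6}\log d})$. If they all have dimension $d-1$, they can be cut
into $O_d(n^{cd^{5/6}\log d})$ simplices whose depth relation is acyclic for
every viewpoint.
\end{theorem}

\section{A quadratic lower bound in three dimensions}

Here a \emph{cutting} of a triangle is any finite family of disjoint,
relatively open, path-connected subsets whose union is dense in the triangle.
The construction uses the hyperbolic paraboloid, as does Chazelle's \cite{Ch},
but one family of rulings alternates between the two sides of the surface.

\begin{theorem}\label{thm:lower}
For every $m\ge1$ there are $n=4m$ pairwise disjoint triangles in $\reals^3$
such that every cutting of them that is acyclic for all viewpoints at infinity
has at least $n^2/32$ pieces.
\end{theorem}
\begin{proof}
For $0\le i,j<2m$, take the pairwise disjoint segments
\[
 a_i=\{(x,\,i,\,ix+(-1)^i/20):-1\le x\le2m\},\qquad
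 b_j=\{(j,\,y,\,jy):-1\le y\le2m\}.
\]
Let $i$ and $j$ be even, and place the viewpoint at infinity in the direction
$v_j=(0,1,j+\frac12)$. Let $i'\in\{i,i+1\}$ and $j'\in\{j,j+1\}$, and put
$s=(-1)^{i'+j'}/10$. Adding $sv_j$ to the point of $b_{j'}$ with $y=i'-s$ gives
the point of $a_{i'}$ with $x=j'$. The directions of $a_{i'}$ and $b_{j'}$ and
the vector $v_j$ are linearly independent, so the two segments cross
transversally in this view. The signs of $s$ give the cycle
\[
 b_j\prec a_i\prec b_{j+1}\prec a_{i+1}\prec b_j .
\]
The four crossings lie in the interiors of four \emph{stretches}: the parts of
$a_i$ and $a_{i+1}$ with $j-\frac14\le x\le j+\frac54$, and the parts of $b_j$
and $b_{j+1}$ with $i-\frac14\le y\le i+\frac54$.

Replace each segment by a very thin triangle that has it as an edge and is
parallel to none of the vectors $v_j$. Define the stretches of the triangles by
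the same inequalities. The \emph{range} of a piece is the interval of its
$x$-coordinates if it comes from some $a_i$, and of its $y$-coordinates if it
comes from some $b_j$.

Suppose that each of the four stretches is contained in the range of a single
piece of its triangle. Each of these pieces contains a path that traverses the
stretch. If the triangles are thin enough, the projections of these paths cross
near each of the four crossings above, with the same signs. So the four pieces
form a cycle.

In an acyclic cutting, therefore, one of the four stretches is contained in the
range of no piece. By density some piece enters this stretch, and its range has
an endpoint there. The $m^2$ choices of $(i,j)$ use pairwise disjoint
stretches, and a range has only two endpoints. Hence there are at least
$m^2/2=n^2/32$ pieces.
\end{proof}

\section{Discussion of related and future research}

Together with \cite{PY}, Theorem~\ref{thm:lower} shows that the worst-case
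number of pieces needed for all viewpoints in $\reals^3$ is $\Theta(n^2)$,
whether the cuts are straight or curved. For a single viewpoint the exponent is
$3/2$ \cite{CEG,AMS}.

\paragraph*{Convex decompositions.}
Let a polyhedron in $\reals^d$ have a boundary that is triangulated by $n$
simplices. Each leaf of the BSP of Theorem~\ref{thm:main} lies entirely inside
or entirely outside it. So the polyhedron, and also its complement, can be
decomposed into $n^{O(d^{5/6}\log d)}$ convex pieces.
Proposition~\ref{prop:high} may be of separate interest, since it allows
intersections. For example, any $n$ flats of dimension at most $d/2$ are
cleared by a tree of size $n^{O(\sqrt d\log d)}$.

\paragraph*{What remains open.}
Our bound is asymptotic in $d$. It improves on \cite{PY} only when $d$ exceeds
a large absolute constant, and it says nothing new about $d=4$. We have not
analyzed the time needed to construct the tree.

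We do not claim that $5/6$ is the right power of $d$. It arises from balancing
the exponent $d^{3/2}/k$ of Section~\ref{sec:high} against the exponent
$Rk+d/R$ of Section~\ref{sec:low}, logarithmic factors aside. For the first,
polynomial partitioning suggests that $d/k$ may be attainable, up to such
factors. The second would improve if the $R$ flats of Lemma~\ref{lem:refute}
could be replaced by a single one.

\appendix
\section*{Appendix}

\section{The proof of Lemma~\ref{lem:balance}}

The argument follows the finiteness criterion for Brascamp--Lieb constants in
\cite{BCCT}. Expectations are over a uniformly random $F\in\G$. Among the
nonzero spaces $U$ of affine functions, choose one that maximizes
\[
 \theta=\EE\dim(N_F\cap U)/\dim U .
\]
Comparison with the space of all affine functions gives $\theta\ge\gamma$. Put
$u=\dim U$ and $M_F=N_F\cap U$, and fix a reference inner product on $U$.

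For another inner product $A$ on $U$ and a subspace $M$, let $\det(A|M)$ be the
$A$-Gram determinant of a reference-orthonormal basis of $M$. It equals $1$ if
$M=\{0\}$. Define
\[
 f(A)=\EE\ln\det(A|M_F)-\theta\ln\det(A|U).
\]

We first show that $f$ is bounded below. Let $e=(e_1,\dots,e_u)$ be a
reference-orthonormal basis of $U$. For $J\subseteq\{1,\dots,u\}$ with
$|J|=\dim M_F$, let $p_{F,J}(e)$ be the absolute value of the $J$-minor of a
reference-orthonormal basis of $M_F$, written in the basis $e$. Call a choice
of such sets $(J_F)_{F\in\G}$ \emph{admissible} if
\[
 \EE\,|J_F\cap\{1,\dots,l\}|\le\theta l\qquad\text{for all }l .
\]
Equality holds automatically for $l=u$.

Given $e$, let $J_F$ be the set of indices $l$ at which
$\dim(M_F\cap\operatorname{span}(e_1,\dots,e_l))$ increases. This choice is
admissible, by the maximality of $\theta$. Moreover $p_{F,J_F}(e)>0$, since the
minor is triangular in a suitable basis of $M_F$. Thus the maximum of
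$\min_Fp_{F,J_F}(e)$ over admissible choices is a positive continuous function
of $e$. By compactness it is at least some $c_0>0$.

Now let $e$ diagonalize $A$, with eigenvalues
$\lambda_1\le\dots\le\lambda_u$, and take an admissible choice whose minors are
all at least $c_0$. The Cauchy--Binet formula gives
$\det(A|M_F)\ge c_0^2\prod_{j\in J_F}\lambda_j$. Therefore
\[
 f(A)\ge2\ln c_0+\sum_{j=1}^u\big(\Pr[j\in J_F]-\theta\big)\ln\lambda_j
 \ge2\ln c_0 .
\]
The last inequality is summation by parts: the partial sums of the coefficients
are nonpositive, their total is zero, and $\ln\lambda_j$ is nondecreasing.

Choose $A$ with $f(A)<\inf f+\theta/10$, and let $P_F$ be the $A$-orthogonal
projection onto $M_F$. For an $A$-unit vector $v$, consider the inner product
$A(a,b)+A(a,v)A(b,v)$. Passing to it multiplies $\det(A|M_F)$ by $1+|P_Fv|^2$
and $\det(A|U)$ by $2$. Hence
\[
 -\theta/10\le\EE\ln(1+|P_Fv|^2)-\theta\ln2 ,
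\]
and so $\EE|P_Fv|^2\ge\theta(\ln2-0.1)\ge\gamma/2$.

Finally, let $y_1,\dots,y_u$ be an $A$-orthonormal basis of $U$, and use it to
identify $U$ with $\reals^u$. The value at $x$ of the function with coefficient
vector $a$ is $\langle a,y(x)\rangle$. If $x\in F$, all functions in $M_F$
vanish at $x$, which means that $P_F\,y(x)=0$. \qed

\section{The proof of Lemma~\ref{lem:cutting}}

This is the usual sampling construction (compare \cite{Me}), with the
dependence on $D$ made explicit. For points $p,q\in\reals^D$, consider the
range $\{\varphi:\varphi(p)>0>\varphi(q)\}$. It is an intersection of two
halfspaces in the coefficient space $\reals^{D+1}$, so these ranges have
VC-dimension $O(D)$. Take a $(\delta/(D+1)^2)$-net for them, of size
$(2D/\delta)^{O(1)}$.

Enclose the given set in a large simplex. Form the arrangement of its facet
hyperplanes and of the zero sets of the nonconstant functions in the net, $h$
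hyperplanes in all. Take the barycentric subdivision of the cells inside the
large simplex.

The $D$-simplices of this subdivision correspond to complete flags of faces
$f_0\subset\dots\subset f_D$. The affine hulls of such a flag are determined by
a sequence of $D$ hyperplanes. Once they are known, $f_0$ is determined and
each $f_j$ is one of at most two faces incident to $f_{j-1}$. So there are at
most $(2h)^D=(2D/\delta)^{O(D)}$ simplices.

The vertices of one simplex lie in a common closed cell, so no function in the
net is positive at one of them and negative at another. A function that takes
both signs in the simplex belongs to the range of one of the fewer than
$(D+1)^2$ ordered pairs of its vertices. Each of these ranges misses the net,
and so has probability less than $\delta/(D+1)^2$. \qed

\begin{thebibliography}{99}
\bibitem{AMS} B. Aronov, E. Y. Miller and M. Sharir, Eliminating depth cycles
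among triangles in three dimensions, arXiv:1607.06136.
\bibitem{AS} B. Aronov and M. Sharir, Almost tight bounds for eliminating depth
cycles in three dimensions, \emph{Discrete Comput. Geom.} 59 (2018), 725--741.
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, The Brascamp--Lieb
inequalities: finiteness, structure and extremals, \emph{Geom. Funct. Anal.} 17
(2008), 1343--1415.
\bibitem{dB} M. de Berg, Removing depth-order cycles among triangles: an
efficient algorithm generating triangular fragments, \emph{Proc. FOCS} 2017;
arXiv:1701.00679.
\bibitem{Ch} B. Chazelle, Convex partitions of polyhedra: a lower bound and
worst-case optimal algorithm, \emph{SIAM J. Comput.} 13 (1984), 488--507.
\bibitem{CEG} B. Chazelle, H. Edelsbrunner, L. J. Guibas, R. Pollack,
R. Seidel, M. Sharir and J. Snoeyink, Counting and cutting cycles of lines and
rods in space, \emph{Comput. Geom.} 1 (1992), 305--323.
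\bibitem{DMS} A. Dumitrescu, J. S. B. Mitchell and M. Sharir, Binary space
partitions for axis-parallel segments, rectangles, and hyperrectangles,
\emph{Discrete Comput. Geom.} 31 (2004), 207--227.
\bibitem{Fo} J. Forster, A linear lower bound on the unbounded error
probabilistic communication complexity, \emph{J. Comput. System Sci.} 65
(2002), 612--625.
\bibitem{FKN} H. Fuchs, Z. M. Kedem and B. F. Naylor, On visible surface
generation by a priori tree structures, \emph{Proc. SIGGRAPH} 1980, 124--133.
\bibitem{Guth} L. Guth, Polynomial partitioning for a set of varieties,
\emph{Math. Proc. Cambridge Philos. Soc.} 159 (2015), 459--469.
\bibitem{HW} D. Haussler and E. Welzl, $\eps$-nets and simplex range queries,
\emph{Discrete Comput. Geom.} 2 (1987), 127--151.
\bibitem{HST} J. Hershberger, S. Suri and C. D. T\'oth, Binary space partitions
of orthogonal subdivisions, \emph{SIAM J. Comput.} 34 (2005), 1380--1397.
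\bibitem{HKLM} M. Hopkins, D. Kane, S. Lovett and G. Mahajan, Point location
and active learning: learning partitions almost optimally, \emph{Proc. FOCS}
2020.
\bibitem{Me} S. Meiser, Point location in arrangements of hyperplanes,
\emph{Inform. and Comput.} 106 (1993), 286--303.
\bibitem{PY} M. S. Paterson and F. F. Yao, Efficient binary space partitions
for hidden-surface removal and solid modeling, \emph{Discrete Comput. Geom.} 5
(1990), 485--503.
\bibitem{Toth} C. D. T\'oth, Binary space partitions: recent developments, in
\emph{Combinatorial and Computational Geometry}, MSRI Publications 52,
Cambridge University Press, 2005.
\bibitem{Ya} M. Yannakakis, Expressing combinatorial optimization problems by
linear programs, \emph{J. Comput. System Sci.} 43 (1991), 441--466.
\end{thebibliography}
\end{document}
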